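# Complete Kähler manifolds with nonnegative bisectional curvature: Yau's scalar curvature estimate and the Stein splitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M^n$ be a complete Kähler manifold with nonnegative holomorphic bisectional curvature. We assume nothing about volume growth or upper curvature bounds. We prove that $\int_{B(x,R)}\mathrm{Scal}\le C(n)R^{2n-2}$ on every ball, which answers Yau's total scalar curvature question in this class with a universal constant. We also prove that the universal cover of $M$ is biholomorphic to the product of a compact Hermitian symmetric space and a Stein manifold. In addition, $\pi_1(M)$ is finitely generated, $M$ has a plurisubharmonic exhaustion, and $\int_M\mathrm{Ric}^n<\infty$. For $n=2$ we determine the universal cover completely.

## 1. Introduction

Manifolds are connected, $n$ is the complex dimension, and $BK$ denotes holomorphic bisectional curvature.

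Chen, Tang and Zhu [CTZ] proved two things about a complete Kähler surface with bounded positive bisectional curvature and Euclidean volume growth. It is biholomorphic to $\mathbb C^2$, and its scalar curvature decays quadratically on average. These results address two general questions of Yau:

- What is the complex structure of a complete Kähler manifold with $BK\ge0$?
- Does $R^{2-2n}\int_{B(x,R)}\mathrm{Scal}$ stay bounded as $R\to\infty$? This higher-dimensional Cohn-Vossen problem was posed for nonnegative Ricci curvature [Y, Problem 9].

**Theorem A.** *If $M^n$ is a complete Kähler manifold with $BK\ge0$, then for all $x\in M$ and $R>0$,*
$$\int_{B(x,R)}\mathrm{Scal}\,dV\le C(n)\,R^{2n-2}.$$

The product of $\mathbb C^{n-1}$ with a cigar shows that the exponent is optimal.

**Theorem B.** *The universal cover of a complete Kähler manifold with $BK\ge0$ is a Kähler product $\mathbb C^k\times X\times N_1\times\dots\times N_l$. Here $X$ is biholomorphic to a compact Hermitian symmetric space. Each $N=N_i$ is noncompact, nonflat and irreducible, and has the following properties.*

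1. *$N$ is Stein, $H^2(N,\mathbb R)=0$, and its canonical bundle is trivial. In particular its Kähler and Ricci forms have global potentials.*
2. *$\int_N\mathrm{Ric}^{\dim N}<\infty$, and the group of holomorphic isometries of $N$ is compact.*
3. *Outside an analytic set of codimension at least two, $N$ is a smooth algebraic variety with only constant units, torsion Picard group, and logarithmic Kodaira dimension $-\infty$.*

**Corollary C.** *Let $M^n$ be complete Kähler with $BK\ge0$. Then $\pi_1(M)$ is finitely generated and virtually abelian, $M$ has a smooth plurisubharmonic exhaustion, and $\int_M\mathrm{Ric}^n<\infty$. If $\mathrm{Ric}>0$ at one point, then $\pi_1(M)$ is finite and $M$ is holomorphically convex.*

**Theorem D.** *The universal cover of a complete Kähler surface with $BK\ge0$ is biholomorphic to $\mathbb C^2$, $\mathbb C\times\mathbb P^1$, $\mathbb P^1\times\mathbb P^1$ or $\mathbb P^2$. If the surface is noncompact and $BK>0$ at one point, it is biholomorphic to $\mathbb C^2$.*

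### Previous results and what is new

*Total curvature.* Petrunin [P] proved the estimate of Theorem A under nonnegative sectional curvature. Under $BK\ge0$ and Euclidean volume growth, quadratic average decay follows from work of Ni, Ni–Tam and Liu (see [L1]). Under $\mathrm{Ric}\ge0$ alone, Hao and Zhu have announced a Riemannian counterexample to Yau's question (see [LZ]).

Yang [Ya] asked the analogous question for $\mathrm{Ric}^k\wedge\omega^{n-k}$. For $k=n$, Datar, Pingali and Seshadri [DPS2] proved finiteness when $BK>0$ and deduced that $\pi_1$ is then finite. Liu and Zhu [LZ] showed that finiteness fails when only $\mathrm{Ric}>0$. Finite generation of $\pi_1$ fails for Riemannian manifolds with $\mathrm{Ric}\ge0$ [BNS].

*Structure.* Mok [M2] classified the compact case. Ni and Tam [NT] produced strictly plurisubharmonic functions on the noncompact factors. They proved Steinness under extra hypotheses, such as Euclidean volume growth or nonnegative sectional curvature outside a compact set.

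Yau's conjecture that a noncompact $M$ with $BK>0$ is $\mathbb C^n$ was proved under Euclidean volume growth by Chau and Tam [CT] for bounded curvature, and by Liu [L2] in general. It was proved for surfaces of positive sectional curvature in [DPS1]. The authors of [DPS2] announce a proof for all surfaces with $BK>0$, and report that OpenAI has announced a proof in all dimensions. I have not seen either manuscript and use neither.

Those announcements, as reported, concern the complex structure under *strict* positivity. That conclusion would give Theorem B(1) and Theorem D when $BK>0$ everywhere. It gives no curvature estimate and does not cover $BK\ge0$. To my knowledge Theorem A is new even for $BK>0$, and the other results are new for $BK\ge0$. I do not prove that a factor $N_i$ of dimension at least three is biholomorphic to Euclidean space, nor Yang's estimates for $1<k<n$.

### Method

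The matrix Harnack inequality of Cao and Ni turns the heat kernel into an explicit function with a logarithmic pole. This gives Theorem A as soon as $\omega$ is exact (§3).

To prove exactness we use the fact that the heat flow on an irreducible factor makes every nonzero positive current strictly positive, a tool of [NT] that is also used in [DPS1]. Hörmander's theorem then replaces such a current by one of strictly smaller growth. So a current of nearly minimal growth must be small.

We use this principle twice. It first kills Chern classes (§4), and an algebraization in the spirit of [M1, CTZ] shows that these span $H^2$ (§§5–6). It then rules out noncompact plurisubharmonic hulls (§7).

## 2. Conventions and standard tools

Write $dd^c=i\partial\bar\partial$, $\operatorname{tr}=\Lambda_\omega$ and $\Delta=\operatorname{tr}dd^c$. Let $\mathrm{Ric}$ be the Ricci form and $S=\operatorname{tr}\mathrm{Ric}$. Lengths are normalized so that $i\sum dz_j\wedge d\bar z_j$ has distance $|z-w|$, and then $\mathrm{Scal}=4S$. The canonical bundle is $K$, and tensor bundles carry the norms induced by the metric $g$. We abbreviate plurisubharmonic to psh.

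Let $H(x,y,t)$ be the kernel of $H_t=e^{t\Delta}$. We freely use the standard consequences of $\mathrm{Ric}\ge0$ [LY, SC]:

- volume comparison;
- the mean value, weak Harnack and parabolic Harnack inequalities;
- two-sided Gaussian bounds for $H$, and Gaussian upper bounds for $|\nabla H|$ and $|\partial_tH|$.

In particular, $\sup_{B(x,\sqrt t)}u\le C\,H_tu(x)$ for subharmonic $u\ge0$.

Cao and Ni [CN] proved that $dd^c\log H\ge-\omega/t$ on every complete Kähler manifold with $BK\ge0$. Since $\operatorname{tr}dd^cH=\partial_tH$, it follows that
$$-\frac Ht\,\omega\le dd^cH\le\Big(\partial_tH+\frac{n-1}tH\Big)\omega. \tag{2.1}$$
By (2.1) and the Gaussian bounds, $\varrho=H_1d(x,\cdot)$ satisfies $|\varrho-d(x,\cdot)|+|d\varrho|+|dd^c\varrho|\le C(n)$. Global integrations by parts use cutoffs that are functions of $\varrho$.

Fix a point $p$ and put $r=d(p,\cdot)$ and $\langle u\rangle_t=H_tu(p)$. A function or current has *polynomial growth* if its mass on $B(p,R)$ is $O(R^N)$ for some $N$. By concavity of the logarithm,
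$$e^\chi\in L^1(M)\quad\Longrightarrow\quad\langle\chi^+\rangle_t\le C\quad(t\ge1). \tag{2.2}$$

**Lemma 2.1 (Jensen's formula).** *Let $u\in L^1_{\rm loc}$ and let $\mu=\Delta u$ be a signed measure. If $u^+$ and $\mu^-$ have polynomial growth, then so do $u$ and $\mu$, and $H_tu-u=\int_0^tH_s\mu\,ds$.*

*Proof.* The function $u'=u-\int_0^1H_s\mu^-ds$ satisfies $\Delta u'\ge-H_1\mu^-\ge-C(1+r)^N$. The mean value inequality bounds $u'$ above by a polynomial in $r$. The weak Harnack inequality then bounds its $L^1$ norm on balls polynomially. Testing against cutoffs bounds $\mu^+$. The formula follows by integrating by parts against $H$. ∎

We use Hörmander's theorem in Demailly's form [Dm, Théorème 5.1]. Let $E$ be a holomorphic line bundle on a complete Kähler manifold, with a singular metric whose curvature dominates a continuous form $\Theta\ge0$. Then every $\bar\partial$-closed $E$-valued $(n,1)$-form $\beta$ with $\int|\beta|_\Theta^2<\infty$ equals $\bar\partial v$ for some $v$ with $\int|v|^2\le\int|\beta|^2_\Theta$.

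**Lemma 2.2.** *For each ball $B$ there is a constant $\kappa$ with the following property. Let $E$ have a singular metric with curvature $\ge0$ on $M$ and $\ge\kappa\omega$ on $2B$.*

1. *For each $x\in B$ where the metric is finite, there is $s\in H^0(K\otimes E)$ with $|s(x)|=1$ and $\int_M|s|^2\le\kappa$.*
2. *If the metric is smooth, the $L^2$ sections of $K\otimes E$ realize every 1-jet at a point of $B$, and every pair of values at two points of $B$.*

*Proof.* Take local sections on coordinate balls, using the Ohsawa–Takegoshi theorem [OT] in case (1). Cut them off and correct them by Hörmander's theorem. At each of the points use a cutoff of $(n+1)\log|z-x|^2$ as an additional weight. ∎

## 3. The scalar curvature estimate, given a line bundle

**Proposition 3.1.** *There is $C_0=C_0(n)$ with the following property. Let $M$ be complete Kähler with $BK\ge0$, let $x\in M$, and put $\nu=\operatorname{vol}B(x,1)$. Suppose a holomorphic Hermitian line bundle $E$ has curvature $a\omega$ with $a\ge C_0/\nu$. Then the $L^2$ sections of $K\otimes E$ realize all 1-jets at $x$, and*
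$$\int_{B(x,1)}S\,dV\le C(n)\,a\nu.$$

*Proof.* Constants depend only on $n$. Put
$$\psi(y)=-\pi^n\int_0^1t^{n-1}H(x,y,t)\,dt\le0.$$
The small-time expansion of $H$ gives $\psi=\log d(x,\cdot)^2+O(1)$ near $x$. By (2.1), $dd^c(t^{n-1}H)\le\partial_t(t^{n-1}H)\,\omega$. Integrating in $t$ gives
$$dd^c\psi\ge-\pi^nH(x,\cdot,1)\,\omega\ge-(C/\nu)\,\omega$$
away from $x$, and hence on $M$. Outside $B(x,1)$ we have $H\le C\nu^{-1}t^{-n}e^{-c/t}$ for $t\le1$, so $\psi\ge-C/\nu$ there.

Choose $C_0$ so large that $a\ge1$ and $a\omega+(n+1)dd^c\psi\ge\omega$. Hörmander's theorem with weight $(n+1)\psi$ gives the assertion on jets.

Let $s$ have the least $L^2$ norm among sections of $K\otimes E$ with a prescribed nonzero value at $x$. Let $\eta$ be a cutoff equal to $1$ on $B(x,1)$ and supported in $B(x,2)$, with $|d\eta|\le2$. Solve $\bar\partial v=\bar\partial\eta\wedge s$ with weight $(n+1)\psi$. Then $v(x)=0$ and $\int|v|^2\le e^{Ca}\int_{B(x,2)}|s|^2$. Comparing $s$ with $\eta s-v$ gives
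$$\int_M|s|^2\le e^{Ca}\int_{B(x,2)}|s|^2.$$

Let $|s|$ attain its maximum over $\bar B(x,2)$ at $y$, and normalize $|s(y)|=1$. Since $H(y,\cdot,1)\le C/\nu$, we get $H_1(|s|^2)(y)\le e^{Ca}$. The Poincaré–Lelong formula gives $\Delta\log|s|^2\ge S-na$. By Lemma 2.1,
$$\int_0^1H_tS(y)\,dt\le na+H_1(\log|s|^2)(y)\le Ca.$$
Finally, $H(y,\cdot,t)\ge c/\nu$ on $B(x,1)$ for $\frac12\le t\le1$. ∎

**Corollary 3.2.** *Theorem A holds if $\omega$ is exact. It also holds if $M$ is compact, irreducible and nonflat.*

*Proof.* By scaling, take $R=1$. If $\omega=d\beta$, the connection $d-ia\beta$ defines a holomorphic line bundle of curvature $a\omega$ for every $a$. Take $a=C_0/\nu$.

In the compact case harmonic $(1,1)$-forms are parallel by Bochner's formula, so they are multiples of $\omega$. Hence $K^{-1}$ has a metric of curvature $a_0\omega$, and $a_0>0$ because $M$ is nonflat. If $a_0\ge C_0/\nu$, Proposition 3.1 would give a nonconstant holomorphic function. So $a_0<C_0/\nu$, and some power of $K^{-1}$ has curvature $a\omega$ with $C_0/\nu\le a\le2C_0/\nu$. ∎

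## 4. Heat flow of currents and vanishing of Chern classes

**In §§4–7, $M$ is simply connected, noncompact, nonflat and de Rham irreducible, with $BK\ge0$.**

Let $P_t=e^{t\Delta}$ be the $L^2$ Hodge heat semigroup on forms. On test forms it commutes with $\partial$, $\bar\partial$, $\Lambda$, $\omega\wedge$ and the Hodge star.

Ni and Tam [NT, Theorem 2.1 and Corollary 2.1] proved the following. If $\beta\ge0$ is a smooth compactly supported $(1,1)$-form, then $P_t\beta\ge0$, and for small $t>0$ its null spaces form a parallel distribution.

It follows that $|P_t\beta|\le CH_t|\beta|$ for all test $(1,1)$-forms. The same bound holds for 1-forms, since $\mathrm{Ric}\ge0$. Thus $P_t$ acts on $(1,1)$-currents of order zero and polynomial growth. It makes them smooth, and $\operatorname{tr}P_tT=H_t\operatorname{tr}T$.

**Lemma 4.1.** *Let $T$ be a closed real $(1,1)$-current of order zero and polynomial growth.*

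1. *$P_tT=T+dd^c\int_0^tH_s\operatorname{tr}T\,ds$.*
2. *If $T\ge0$ and $B,B'$ are balls, then $P_1T\ge c\,\|T\|(B)\,\omega$ on $B'$, where $c=c(B,B')>0$.*
3. *If $T\ge0$, then $t\,H_t\operatorname{tr}T(x)$ is nondecreasing in $t$ for every $x$.*

Part (3) is Ni's monotonicity formula [N].

*Proof.* (1) Let $\gamma=P_s\gamma_0$ for a test $(n-1,n-1)$-form $\gamma_0$. The Kähler identities give
$$\Delta\gamma=\Lambda dd^c\gamma+i\bar\partial\Lambda\partial\gamma-i\partial\Lambda\bar\partial\gamma+dd^c\Lambda\gamma.$$
The forms $\gamma$, $\Delta\gamma$, $\partial\gamma$, $\bar\partial\gamma$ and $dd^c\gamma$ have Gaussian decay, because their Hodge duals are heat flows of test $(1,1)$-forms, 1-forms or functions. Since $T$ is closed, the last three terms contribute zero after integration by parts with cutoffs. Hence
$$\frac d{ds}\int T\wedge P_s\gamma_0=\int(\operatorname{tr}T)\,P_s\,dd^c\gamma_0,$$
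which is (1).

(2) Let $\beta\ge0$ be a nonzero test form. By irreducibility $P_t\beta>0$ for small $t$, and hence for all $t>0$. By the semigroup property, the smooth kernel $P_1(x,y)$ sends nonzero semipositive forms at $y$ to positive forms at $x$. Now use compactness.

(3) For $n\ge2$ we have $\int dd^cH\wedge T\wedge\omega^{n-2}=0$. So in every dimension $\int\Delta H\operatorname{tr}T=\int\langle dd^cH,T\rangle$. By (2.1) this is at least $-t^{-1}\int H\operatorname{tr}T$. ∎

In particular, if $u$ is psh of polynomial growth, then $dd^cH_tu=P_t\,dd^cu$, and $H_tu(x)$ is convex in $\log t$.

We measure growth by
$$L(t)=\int_1^t\langle S\rangle_s\,ds.$$
A Busemann function $b$ is psh [W]. For suitable $c$, the function $u=\max(b,c)$ is not pluriharmonic, so $H_1u$ is strictly psh and has at most linear growth. Lemma 2.2 gives a holomorphic $n$-form $s_0\ne0$ with $|s_0|^2e^{-CH_1u}\in L^1$.

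We have $dd^c\log|s_0|^2=\mathrm{Ric}+2\pi[s_0=0]$, and $\langle\log|s_0|^2\rangle_t\le C\sqrt t$ by (2.2). By Lemmas 2.1 and 4.1(3), both currents $T=\mathrm{Ric}$ and $T=[s_0=0]$ have polynomial growth and satisfy
$$\sup_{t\ge1}\langle\operatorname{tr}T\rangle_t<\infty. \tag{4.1}$$
Since $S\not\equiv0$, the same lemmas give
$$c\log t\le L(t)\le C\sqrt t. \tag{4.2}$$

**Proposition 4.2.** *Let $E$ be a holomorphic line bundle with a singular metric whose curvature is positive, has polynomial growth, and satisfies (4.1). Then $c_1(E)=0$ in $H^2(M,\mathbb R)$.*

*Proof.* Fix a ball $B$. By Lemmas 4.1 and 2.2 there is a constant $m_B$ with the following property. Suppose $T\ge0$ is a curvature current of polynomial growth on any line bundle $F$, and $\|T\|(B)\ge m_B$. Then $F$ has a smooth metric of curvature $P_1T$, and $K\otimes F$ has a section $s$ with $|s(p)|=1$ and $\int|s|^2\le\kappa$.

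Fix $k\ge1$. Let $\mathcal C$ be the set of positive curvature currents of polynomial growth on the bundles $E^k\otimes K^j$, $j\ge0$. For $0<\lambda<1$ put
$$I(T)=\int_1^\infty e^{-\lambda t}\langle\operatorname{tr}T\rangle_t\,dt.$$
Choose $T\in\mathcal C$ with $I(T)\le\inf_{\mathcal C}I+1$. By (4.1), $I(T)\le C_k/\lambda$.

Suppose $\|T\|(B)\ge m_B$, and take $s$ as above. The current
$$T'=2\pi[s=0]=P_1T-\mathrm{Ric}+dd^c\log|s|^2$$
lies in $\mathcal C$ by Lemma 2.1. Jensen's formula at $p$ gives
$$\int_0^t\langle\operatorname{tr}T'+S-\operatorname{tr}P_1T\rangle_{t'}\,dt'=\langle\log|s|^2\rangle_t\le C+n\log^+(1/t).$$
Multiply by $\lambda e^{-\lambda t}$ and integrate over $t>0$. This yields
$$I(T')+I(\mathrm{Ric})\le e^\lambda I(T)+C\le I(T)+C_k'.$$
Since $I(T')\ge I(T)-1$, we get $I(\mathrm{Ric})\le C_k'+1$. This is false for small $\lambda$, by (4.2).

So for each $k$ there is $j\ge0$ such that $E^k\otimes K^j$ has a positive curvature current of mass less than $m_B$ on $B$. For a closed test $(2n-2)$-form $\beta$ supported in $B$, this gives
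$$|k\,c_1(E)\cdot\beta+j\,c_1(K)\cdot\beta|\le C_\beta,$$
with $C_\beta$ independent of $k$.

The hypothesis holds for $E=K$, with the current $2\pi[s_0=0]$. Letting $k\to\infty$ gives $c_1(K)\cdot\beta=0$. For general $E$ it then gives $c_1(E)\cdot\beta=0$. Poincaré duality completes the proof. ∎

## 5. The algebraic structure

For an integer $m\ge0$, let $\mathcal T_m$ be the set of quasi-psh functions $w$ such that $w^+$ has polynomial growth,
$$T_w:=m\,\mathrm{Ric}+dd^cw\ge0,\qquad\text{and}\qquad D(w):=\limsup_{t\to\infty}\frac{\langle w^+\rangle_t}{L(t)}<\infty.$$
Jensen's formula reads $\int_1^t\langle\operatorname{tr}T_w\rangle_s\,ds=mL(t)+\langle w\rangle_t-\langle w\rangle_1$. With Lemma 4.1(3) and (4.2) it gives
$$\langle|w|\rangle_t=O(L(t)),\qquad\langle\operatorname{tr}T_w\rangle_t=O(1). \tag{5.1}$$
Also $L(t+1)=L(t)+O(1)$, so $D(H_1w)\le D(w)$.

A holomorphic section $\sigma$ of $K^{-m}$ is *tempered* if $\sigma=0$ or $\log|\sigma|^2\in\mathcal T_m$. Tempered sections form a graded ring. Put
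$$\varphi=\tfrac12\int_0^1H_sS\,ds,\qquad\theta=\mathrm{Ric}+dd^c\varphi=\tfrac12(\mathrm{Ric}+P_1\mathrm{Ric})>0.$$
Then $\varphi\ge0$ is smooth, $\varphi\in\mathcal T_1$, and $D(\varphi)=0$.

**Lemma 5.1.** *For each ball $B$ and all $w\in\mathcal T_m$,*
$$\|T_w\|(B)\le C_B\,(m+D(w)).$$
*For $m=0$ the upper limit defining $D$ may be replaced by a lower limit. In particular, $\operatorname{ord}_p\sigma\le C(m+D(\log|\sigma|^2))$ for tempered $\sigma\neq0$.*

*Proof.* Let $\mu=\|T_w\|(B)>0$ and $w'=(C/\mu)(H_1w+2m\varphi)$. Choose $C=C(B)$ so that $(C/\mu)P_1T_w$ satisfies the positivity hypothesis of Lemma 2.2 near $p$.

If $m=0$, there is an $n$-form $s\neq0$ with $|s|^2e^{-w'}\in L^1$. Jensen's formula and (2.2) give
$$L(t)\le\langle\log|s|^2\rangle_t+O(1)\le(C/\mu)\langle w\rangle_t+O(1),$$
which is the claim.

If $m>0$, we may assume $\mu\ge Cm$. Then $\mathrm{Ric}+dd^cw'\ge(C/\mu)P_1T_w$. Lemma 2.2 with $E=K^{-1}$ gives a holomorphic function $f\not\equiv0$ with $f(p)=0$ and $|f|^2e^{-w'}\in L^1$. Hence $D(\log|f|^2)\le(C/\mu)D(w)$. The zero divisor of $f$ has mass at least $c>0$ near $p$, so the case $m=0$ gives $\mu\le C'D(w)$. ∎

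Consequently, for $w\in\mathcal T_l$, the sections $\sigma$ of $K^{-m}$ with $|\sigma|^2e^{-w}\in L^1$ are tempered and form a finite-dimensional space. Let $W_m$ be this space for $w=(m+1)\varphi$. For large $m$ it separates points and 1-jets on any given ball.

**Proof of Theorem B(2).** Lemma 5.1 gives $\dim W_m\le Cm^n$. On the other hand, $W_m$ is the space of $L^2$ sections of $K\otimes E^{m+1}$, where $E=K^{-1}$ has curvature $\theta>0$.

Tian's peak sections [T] need only Hörmander's theorem. They show that the Bergman volume form of $W_m$, divided by $m^n$, has pointwise lower limit at least $c_n\theta^n$. By Fatou's lemma $\int\theta^n<\infty$, and so $\int\mathrm{Ric}^n<\infty$.

Holomorphic isometries preserve $\theta^n$. An unbounded orbit would give infinitely many disjoint balls of equal positive mass. So orbits are bounded and the group is compact. ∎

Let $\mathcal M$ be the field of quotients of tempered sections of equal degree.

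**Lemma 5.2.** *If $f_1,\dots,f_n\in\mathcal M$ are algebraically independent, then $\mathcal M$ is a finite extension of $\mathbb C(f_1,\dots,f_n)$.*

*Proof.* This is Siegel's argument. Let $h\in\mathcal M$, and consider polynomials of degree at most $k$ in $f$ and at most $e$ in $h$. After clearing denominators they give sections which, if nonzero, vanish at $p$ to order at most $C_1k+C_he$. Here $C_1$ is independent of $h$.

There are about $(e+1)k^n/n!$ monomials. Letting $k\to\infty$, we find a relation as soon as $e+1>C_1^n$. So all elements of $\mathcal M$ have bounded degree, and the primitive element theorem applies. ∎

Such $f_i$ exist, because quotients of sections in $W_m$ give local coordinates.

**Lemma 5.3.** *Let $\sigma,\sigma'$ be tempered sections of $K^{-m}$ with $f=\sigma/\sigma'$ nonconstant. Then $\log|\sigma'^2df|^2\in\mathcal T_{2m}$, and $\langle\log^+|df/f|\rangle_t=o(L(t))$.*

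*Proof.* Let $w=\log(|\sigma|^2+|\sigma'|^2)\in\mathcal T_m$. Then $|\sigma'^2df|^2\le e^{2w}\operatorname{tr}T_w$ almost everywhere. The first claim follows from (5.1), concavity of the logarithm, and Griffiths seminegativity of $T^*M$.

For the second claim we use the Carlson–Griffiths potential on $\mathbb P^1$,
$$\eta(z)=-\log\big(2+\log(1+|z|^{2})\big)-\log\big(2+\log(1+|z|^{-2})\big).$$
The function $\eta\circ f+2w$ lies in $\mathcal T_{2m}$. The trace of its current dominates $c|df/f|^2/(1+\log^2|f|)$. By (5.1) and concavity, $\langle\log^+|df/f|\rangle_t=O(\log L(t))$. ∎

**Proposition 5.4.** *Every $x_0\in M$ has a dense open neighborhood that is mapped biholomorphically, by elements of $\mathcal M$, onto a smooth affine variety with function field $\mathcal M$.*

*Proof.* Choose $\sigma_0,\dots,\sigma_n\in W_m$ such that $\sigma_0(x_0)\neq0$ and the $f_i=\sigma_i/\sigma_0$ are coordinates at $x_0$. Put $J=df_1\wedge\dots\wedge df_n$. By Lemma 5.3, $\sigma_0^{2n}J$ is tempered. So the coefficient of any tempered section, in the frame given by a power of $J$, lies in $\mathcal M$.

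Let $M'=\{\sigma_0\ne0,\ \sigma_0^{2n}J\neq0\}$. On $M'$ we write $g$ as a matrix in the coordinates $f$, and $d\lambda$ for Lebesgue measure.

*Step 1: an open embedding.* Let $\bar V\to\mathbb C^n$ be the normalization of $\mathbb C^n$ in $\mathcal M$. Its regular functions are integral over $\mathbb C[f]$, hence holomorphic on $M'$. This gives a lift $M'\to\bar V$ of $f$.

Since $\bar V$ is locally irreducible, the lift is a local biholomorphism into the étale locus $V^\circ$. It is injective because $\mathcal M$ separates points. We regard $M'$ as an open subset of $V^\circ$. Let $\delta(x)\le1$ be the largest radius, truncated at $1$, of a coordinate ball about $x$ contained in $M'$.

*Step 2: upper bounds.* Let $w\in\mathcal T_l$, and let $u=w-\frac lm\log|\sigma_0|^2$, which is psh on $M'$. We claim that for each $\varepsilon>0$ there is a Zariski neighborhood $V\subset V^\circ$ of $x_0$ such that
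$$e^u\le C_\Sigma\,\delta^{-\varepsilon}\quad\text{on }M'\cap\Sigma,\text{ for every compact }\Sigma\subset V. \tag{5.2}$$
Replacing $w$ by a multiple, we may assume that $m$ divides $l$ and that $\varepsilon=2$.

Let $x\in M'\cap\Sigma$. Ohsawa–Takegoshi gives a holomorphic function $a$ on the ball of radius $\delta=\delta(x)$, with $a(x)=1$ and $\int|a|^2e^{-u}d\lambda\le C\delta^{2n}e^{-u(x)}$.

Trivialize $E=K^{-l-(n+1)m}$ on $M'$ by a power of $\sigma_0$. The weight
$$u+n\log|f-f(x)|^2+\log(1+|f|^2)$$
extends to a semipositive singular metric on $E$ over $M$. Relative to the metric induced by $g$, its weight is at most $\tilde w+C_\Sigma$, where $\tilde w=w+(n+1)\log\sum|\sigma_i|^2$.

Cut off $aJ$ and correct it by Hörmander's theorem. We obtain a section $s$ of $K\otimes E$ with coefficient $1$ at $x$ and $\int|s|^2e^{-\tilde w}\le C_\Sigma\delta^{-2}e^{-u(x)}$.

The $L^2$ space with weight $\tilde w$ is finite-dimensional and independent of $x$. Let $h_j\in\mathcal M$ be the coefficients of an orthonormal basis. Then $e^{u(x)}\le C_\Sigma\delta^{-2}\sum|h_j(x)|^2$. The $h_j$ are holomorphic at $x_0$, hence regular on a Zariski neighborhood of $x_0$. This proves (5.2).

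*Step 3: an integral bound for the metric.* By Lemma 5.3, (5.2) applies to $e^u=\sum|df_i|^2$. It also applies to $w=\varphi$. Write $\sigma_0=h_0J^{-m}$ and shrink $V$ so that $h_0$ is a unit. On $M'\cap\Sigma$ we obtain
$$\|g^{-1}\|\le C\delta^{-\varepsilon},\qquad e^{-\varphi}\det g\ge c\,\delta^{\varepsilon}. \tag{5.3}$$

Put $q=n+1$. By Lemma 2.2, for some $k$ there is a section $\sigma$ of $K^{-(q+k-1)}$ with $\sigma(x_0)\neq0$ and $|\sigma|^2e^{-k\varphi}\in L^1$. Shrink $V$ so that the coefficient of $\sigma$ is a unit. Then $(\det g)^{q+k}e^{-k\varphi}$ is $d\lambda$-integrable on $M'\cap\Sigma$. Since $\|g\|\le\|g^{-1}\|^{n-1}\det g$, taking $\varepsilon$ small gives
$$\int_{M'\cap\Sigma}\|g\|^{q}\,\delta\,d\lambda<\infty. \tag{5.4}$$

*Step 4: $V\subset M'$.* Suppose not. Then some coordinate ball, relatively compact in $V$ and contained in $M'$, has a boundary point $z\notin M'$.

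Cover the radius toward $z$ by a chain of overlapping balls $B_i$, with centers $z_i$ and geometrically decreasing radii $\delta_i$, on which $\delta$ is comparable to $\delta_i$. Apply Morrey's inequality with exponent $2q$ to distance functions. By (5.4),
$$\operatorname{diam}_gB_i\le C\delta_i^{1/q}\Big(\int_{B_i}\|g\|^qd\lambda\Big)^{1/(2q)}\le C\delta_i^{1/(2q)}.$$
By completeness $z_i\to z'\in M$, with $d(z_i,z')\le C\delta_i^{1/(2q)}$.

By (5.3), the norms of the smooth sections $\sigma_0$ and $\sigma_0^{2n}J$ at $z_i$ are at least $c\delta_i^{C(n,m)\varepsilon}$. For small $\varepsilon$, neither can vanish at $z'$. So $z'\in M'$ and $z'=z$, a contradiction.

Finally, shrink $V$ to be affine. ∎

We call these neighborhoods *charts*. A chart $U$ is exactly the set of points where all elements of its coordinate ring are holomorphic. Indeed, near such a point those elements define a map into $U$ that is the identity on a dense set.

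Hence the intersection of two charts is Zariski open in each, and the transition maps are regular. Every finite union $Y$ of charts is therefore a smooth algebraic variety, and $M$ is an increasing union of such $Y$.

## 6. Vanishing of the second cohomology

**Lemma 6.1.** *Let $k,l\ge1$. Let $\alpha$ be a section of $(\Omega^k)^{\otimes l}$ on a chart, logarithmic on a normal crossings compactification. If $\alpha$ extends holomorphically to $M$, then $\alpha=0$.*

*Proof.* The logarithmic cotangent bundle is locally framed by forms $df/f$ with $f\in\mathcal M$. By compactness, $|\alpha|\le C(1+\sum|df_j/f_j|)^{kl}$ for finitely many $f_j$.

Suppose $\alpha\ne0$. Then $u=\log|\alpha|^2$ is psh, and $D(u)=0$ by Lemma 5.3. By Lemma 5.1, $\max(u,c)$ is pluriharmonic for every $c$. So $u$ is constant.

Bochner's formula now shows that $\alpha$ is parallel, and that $\mathrm{Ric}$ vanishes on the smallest subbundle $F\subset T^*M$ with $\alpha\in F^{\otimes kl}$. This subbundle is parallel and nonzero, so it is $T^*M$. Then $M$ is flat, a contradiction. ∎

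**Proposition 6.2.** *We have $H^2(M,\mathbb R)=0$, the bundle $K$ is trivial, and Theorem B(3) holds. The ring $A=\mathcal M\cap\mathcal O(M)$ has fraction field $\mathcal M$ and only constant units. There is a smooth $\rho\in\mathcal T_0$ with $dd^c\rho=\mathrm{Ric}$.*

*Proof.* As $Y$ increases, its finite-dimensional spaces of logarithmic 1-forms and 2-forms decrease. By Lemma 6.1 they are zero for some $Y_0$, and so for all $Y\supset Y_0$. In particular the units on such a $Y$ are constant.

Let $\bar Y$ be a normal crossings compactification of such a $Y$. By Deligne [De], $F^2H^2(Y)$ is the space of logarithmic 2-forms, so it vanishes. The Hodge types $(a,b)$ of $H^2(Y)$ satisfy $a,b\le2\le a+b$. By symmetry only $(1,1)$ occurs. Thus $H^2(Y,\mathbb Q)$ is pure of weight two, and so it is the quotient of $H^2(\bar Y,\mathbb Q)$ by the classes of boundary divisors.

Hodge symmetry also gives $H^1(\bar Y,\mathcal O)=H^2(\bar Y,\mathcal O)=0$, so $\operatorname{Pic}\bar Y=H^2(\bar Y,\mathbb Z)$. Hence
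$$\operatorname{Pic}(Y)\otimes\mathbb Q\cong H^2(Y,\mathbb Q).$$

Every prime divisor of $Y$ is the intersection of $Y$ with a component $Z$ of the zero set of a tempered section. By (5.1), $[Z]$ satisfies (4.1), so its class vanishes by Proposition 4.2. Therefore $H^2(Y,\mathbb Q)=0$ and $\operatorname{Pic}Y$ is torsion. Homology commutes with increasing unions, so $H^2(M,\mathbb R)=0$.

Suppose the analytic set $M\setminus Y_0$ contained a divisor. On some larger $Y$, a multiple of it would be the divisor of a nonconstant rational function. That function would be a unit on $Y_0$, which is impossible. So $M\setminus Y_0$ has codimension at least two.

By Hartogs' theorem, $A$ is the ring of regular functions on $Y_0$. Likewise, logarithmic pluricanonical forms on $Y_0$ extend to $M$, and so vanish by Lemma 6.1. Since $\operatorname{Pic}Y_0$ is torsion, $A$ has fraction field $\mathcal M$.

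For the same reason some $K^l$ has a rational section $\Omega$ without zeros or poles on $M$. As $M$ is simply connected, an $l$-th root of $\Omega$ trivializes $K$. Put $\rho=\frac1l\log|\Omega|^2$. For $0\ne\sigma\in W_m$ we have $\Omega^m\sigma^l\in\mathcal M$, so $\rho\in\mathcal T_0$ by (5.1). ∎

## 7. Steinness

By (5.1), $A$ consists exactly of the tempered holomorphic functions. We need two compactness facts.

**Lemma 7.1.** *Let $d<\infty$.*

1. *The functions $f\in A$ with $D(\log|f|^2)\le d$ span a finite-dimensional space $A_d$.*
2. *The functions $\psi\in\mathcal T_0$ with $D(\psi)\le d$ and median zero on $B(p,1)$ are locally uniformly bounded above, and precompact in $L^1_{\rm loc}$.*

*Proof.* (1) By the mean value inequality, these functions satisfy
$$\limsup_{t\to\infty}L(t)^{-1}\sup_{B(p,\sqrt t)}\log|f|^2\le Cd,$$
and hence so do their linear combinations. By (4.2) there are $t_i\to\infty$ with $L(at_i)\le aL(t_i)$ for all $a\ge1$: maximize $L(t)/t$ over $[i,\infty)$. The Gaussian bound then gives $\langle\log^+|f|^2\rangle_{t_i}\le(C'd+o(1))L(t_i)$. So Lemma 5.1 bounds $\operatorname{ord}_pf$ on the span.

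(2) By Lemma 5.1, the mass of $\Delta\psi^+$ is uniformly bounded on each smooth bounded domain containing $B(p,1)$. On such a domain, $\psi^+$ is a nonnegative harmonic function minus a Green potential that is bounded in $L^1$. Since $\psi^+$ vanishes on half of $B(p,1)$, Harnack's inequality bounds the harmonic part on compact subsets. Since $\psi\ge0$ on half of $B(p,1)$, precompactness follows. ∎

**Proposition 7.2.** *$M$ is Stein.*

*Proof.* It suffices to show that the hull of each compact set with respect to continuous psh functions is compact. The usual construction then gives a continuous psh exhaustion. Adding $e^{H_1\rho}$ makes it strictly psh, and the Grauert–Narasimhan theorem applies.

Suppose that some hull contains a sequence $x_j\to\infty$. Then
$$\sup_jH_t(\psi^+)(x_j)<\infty\qquad\text{for all }\psi\in\mathcal T_0,\ t>0. \tag{7.1}$$
In particular, for each fixed $R$, every $\psi\in\mathcal T_0$ is bounded above on $B(x_j,R)$ uniformly in $j$.

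*Step 1: the geometry near $x_j$.* Choose algebraically independent $f_1,\dots,f_n\in A$. Every nonzero $h\in A$ divides, in $A$, a nonzero polynomial in $f$: take the constant term of an algebraic relation for $h$. Using a chart, we can therefore choose a polynomial $Q\ne0$ such that
$$f:\{Q(f)\neq0\}\to\{Q\neq0\}$$
is a finite covering.

Write $(df_1\wedge\dots\wedge df_n)^l=h_1\Omega$ with $h_1\in A$. In the coordinates $f$ we have $\det g=|h_1|^{-2/l}e^{-\rho}$. Lemma 2.2 gives $0\ne h_2\in A$ with $|h_2|^2e^{-n\rho-CH_1\rho}\in L^1$. We may assume that $h_1h_2$ divides $Q(f)$.

By (7.1), the functions $|df_i|$, $H_1\rho$ and $|Q(f)/h_i|$ are bounded above on $B(x_j,3)$. Hence, for some $N$,
$$\int_{B(x_j,3)}|Q(f)|^N\|g\|^{n+1}d\lambda\le C. \tag{7.2}$$

Put
$$\psi_0=\log|Q(f)|^2+\rho,\qquad\tau_j=-H_1\psi_0(x_j).$$
By (7.1), the value of $H_1$ at $x_j$ on either summand of $\psi_0$ is at least $-\tau_j-C$. So there is $y_j\in B(x_j,1)$ with $\log|Q(f(y_j))|\ge-C(1+\tau_j^+)$. The points $f(y_j)$ are bounded and the covering is proper. Since $y_j\to\infty$, it follows that $\tau_j\to+\infty$.

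A Euclidean ball of radius $e^{-C\tau_j}$ about $f(y_j)$ lifts to $M$, and $|Q|\ge e^{-C\tau_j}$ on it. Apply Morrey's inequality to $\min(d(y_j,\cdot),1)$ and use (7.2). This shows that the concentric ball of radius $e^{-C_2\tau_j}$ lifts into $B(y_j,1)$, for some constant $C_2$.

We deduce three estimates:
$$\sup_{B(x_j,2)}|h|\ge e^{-C_h\tau_j}\quad\text{for each }0\neq h\in A; \tag{7.3}$$
$$H_1(\chi^+)(x_j)=o(\tau_j)\quad\text{whenever }e^\chi\in L^1; \tag{7.4}$$
$$H_1\varphi(x_j)=o(\tau_j). \tag{7.5}$$

Estimate (7.3) is clear for polynomials in $f$. Every $h$ divides one, and the quotient is bounded on $B(x_j,2)$.

For (7.4), consider $u=\max(\log|f-f(y_j)|^2,-2C_2\tau_j-1)$. It is $O(\tau_j)$ on balls of fixed radius about $x_j$, and $(dd^cu)^n$ has mass at least $(2\pi)^n$ in $B(x_j,2)$. Integrating by parts $n$ times with cutoffs bounds this mass by $C\tau_j^n\operatorname{vol}B(x_j,1)$. Hence $H(x_j,\cdot,1)\le C\tau_j^n$, and (7.4) follows by concavity of the logarithm.

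For (7.5), convexity in $\log t$ gives, for every $t>2$,
$$2H_1\varphi(x_j)=(H_2\rho-H_1\rho)(x_j)\le\frac{\log2}{\log t}\,(\tau_j+C_t).$$

*Step 2: depth.* For $a>0$, say that $\psi\in\mathcal T_0$ has *depth at least $a$* if
$$H_1\big((\psi+a\tau_j)^+\big)(x_j)=o(\tau_j).$$
The function $t\mapsto\limsup_j\tau_j^{-1}H_t((\psi+a\tau_j)^+)(x_j)$ is convex in $\log t$. By (7.1) it takes values in $[0,a]$, so it is constant. Depth has the following properties.

- If $\psi$ has depth at least $a$, so does $H_1\psi$. (Take $t=2$.)
- If $\psi\le-a\tau_j$ on $B(x_j,1)$ for large $j$, then $\psi$ has depth at least $a$. (Let $t\to0$.) By (7.1) and the parabolic Harnack inequality, this applies to $H_2\psi_0$ for some $a>0$.
- The $h\in A$ for which $\log|h|^2$ has depth at least $a$ form, together with $0$, a vector space $A^a$. By (7.3) and the mean value inequality, $\bigcap_aA^a=0$.

Thus
$$d_*=\inf\{D(\psi):\psi\in\mathcal T_0\text{ has depth at least }1\}$$
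is finite. Choose a minimizing sequence $\psi_i$, $i\ge1$. Adding constants changes neither depth nor $D$. By Lemma 7.1(2) we may therefore assume that $\psi_i$ has median zero on $B(p,1)$, and that $\psi_i\to\psi$ in $L^1_{\rm loc}$ and almost everywhere.

*Step 3: $dd^c\psi\neq0$.* Suppose otherwise. Then $\psi=\log|e^F|^2$ for a holomorphic function $F$.

Fix $C_3$ so that $w_0=C_3H_1\rho$ satisfies the positivity hypothesis of Lemma 2.2 for $B(p,1)$. Let $W\subset A$ be the finite-dimensional space of holomorphic $h$ with $|h|^2e^{-w_0}\in L^1$.

Fix an integer $m\ge1$, and choose $z_i\in B(p,1)$ with $\psi_i(z_i)\ge0$. Lemma 2.2(1) gives holomorphic functions $h_i$ with
$$|h_i(z_i)|\ge c,\qquad\int|h_i|^2e^{-m\psi_i-w_0}dV\le C.$$
By (2.2) and (7.4), all $h_i$ lie in the finite-dimensional space $A_d\cap A^m$, for some $d=d(m)$. They are locally uniformly bounded. So a subsequence converges to a nonzero $h\in A^m$.

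By Fatou's lemma $he^{-mF}\in W$. Then $e^{mF}$ is a unit of $A$, hence constant, and so $h\in W$. Thus $W\cap A^m\ne0$ for every $m$. Since $W$ is finite-dimensional, this contradicts $\bigcap A^m=0$.

So on some ball the masses of $dd^c\psi_i$ are bounded below for large $i$. By Lemma 5.1, $d_*>0$. By Lemma 4.1(2), there is $k$ such that $kH_1\psi_i$ satisfies the positivity hypothesis of Lemma 2.2 near $p$ for all large $i$.

*Step 4: improving the minimizing sequence.* Put $d=k(d_*+1)$. Let $G=\log\sum|v|^2$, where $v$ runs over a basis of $A_d$ that contains $1$. Choose $\sigma_0,\dots,\sigma_n\in W_m$ with algebraically independent quotients.

By Lemma 5.2, each $v$ satisfies a relation $\sum_{\mu\le e}a_\mu v^\mu=0$. Here the $a_\mu$ are homogeneous polynomials of one degree in $\sigma_0,\dots,\sigma_n$, and $a_e\neq0$. It follows that $|a_ev|\le\sum|a_\mu|$.

Let $\sigma\in H^0(K^{-m'})$ be the product of these leading coefficients. By the definition of $W_m$,
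$$\log|\sigma|^2+G\le C(1+\varphi+\chi^+)\quad\text{for some }\chi\text{ with }e^\chi\in L^1.$$

Fix $\varepsilon>0$ with $\varepsilon m'\le1$, so that $\mathrm{Ric}+\varepsilon\,dd^c\log|\sigma|^2\ge0$. Apply Lemma 2.2(1) to $K^{-1}$ with the weight $kH_1\psi_i+\varepsilon\log|\sigma|^2$. It gives a holomorphic function $h\ne0$ with
$$\log|h|^2+\varepsilon G\le kH_1\psi_i+C(1+\varphi+\chi^++\chi_i^+),\qquad e^{\chi_i}\in L^1. \tag{7.6}$$

Since $G\ge0$, (2.2) gives $h\in A_d$ for large $i$. By (7.4) and (7.5), also $h\in A^k$.

Because $h\in A_d$, we have $\log^+|h|^2\le G+C$. Substituting this into (7.6) gives $(1+\varepsilon)D(\log|h|^2)\le kD(\psi_i)$. The function $\frac1k\log|h|^2$ has depth at least $1$, so
$$(1+\varepsilon)\,d_*\le D(\psi_i).$$
Here $\varepsilon$ is independent of $i$, while $D(\psi_i)\to d_*>0$. This is a contradiction. ∎

## 8. Proofs of the main theorems

**Theorem B.** The de Rham factors of the universal cover are Kähler with $BK\ge0$. The product $X$ of the compact factors is biholomorphic to a compact Hermitian symmetric space by Mok [M2]. The assertions about the noncompact nonflat factors were proved in §5 and in Propositions 6.2 and 7.2. On a Stein manifold every exact real $(1,1)$-form is $dd^c$-exact, which gives the Kähler potential. ∎

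**Theorem A.** A ball in the universal cover maps onto the ball of the same radius in $M$, and $S\ge0$. So we may assume that $M$ is simply connected. The estimate holds on each de Rham factor, by Corollary 3.2 and Proposition 6.2. A ball in a product lies in the product of the balls of the same radius. Scalar curvature is additive, so volume comparison gives the estimate on $M$. ∎

**Corollary C.** Write the universal cover as $\mathbb C^k\times X\times N$, where $N=\prod N_i$. Holomorphic isometries permute the irreducible factors. By Theorem B(2), those of $X\times N$ therefore form a compact group.

Hence $\pi_1(M)$ maps to the isometry group of $\mathbb C^k$ with finite kernel and discrete image. By Bieberbach's theorem, $\pi_1(M)$ is finitely generated and virtually abelian. Moreover it acts cocompactly on some real affine subspace of $\mathbb C^k$.

The squared distance to this subspace is convex. Add to it a smooth psh exhaustion of $N$, averaged over the holomorphic isometry group of $N$. The sum descends to a psh exhaustion of $M$.

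If $k>0$, then $\mathrm{Ric}^n=0$. If $k=0$, its integral is finite by Theorem B(2). If $\mathrm{Ric}>0$ somewhere, then $k=0$. In that case $M$ is a finite quotient of $X\times N$, hence holomorphically convex. ∎

**Theorem D.** A one-dimensional factor $N_i$ is a noncompact algebraic curve of logarithmic Kodaira dimension $-\infty$, so it is $\mathbb C$. In view of Theorem B, it remains to identify a two-dimensional factor $N$.

The set $N\setminus Y_0$ is discrete, and each of its points is an end of the algebraic surface $Y_0$. So it is finite, and $N$ is a finite union of charts, hence algebraic. Its logarithmic Kodaira dimension is $-\infty$ by Lemma 6.1.

Being Stein, $N$ has the homotopy type of a 2-complex. So $H_2(N,\mathbb Z)$ is torsion-free, and it vanishes because $H^2(N,\mathbb R)=0$. Since $N$ is simply connected, it is contractible. A smooth contractible algebraic surface of logarithmic Kodaira dimension $-\infty$ is isomorphic to $\mathbb C^2$, by the theorem of Fujita, Miyanishi and Sugie [F, Mi].

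Finally, suppose the surface is noncompact and $BK>0$ at one point. Its universal cover is then irreducible and noncompact, so it is $\mathbb C^2$. By Corollary C the deck group is finite. It acts freely on a contractible manifold, so it is trivial. ∎
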